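\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{HJ}{Hales--Jewett theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Monochromatic combinatorial lines of length four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A colouring of $[4]^n$ was known to contain a monochromatic combinatorial line when the number of colours is at most a small multiple of $\log^* n$. We raise this to a small multiple of $\log\log\log n$.
\end{abstract}

\section{Introduction}

Take a word of length $n$ over the alphabet $[m]\cup\{*\}$ in which the wildcard $*$ occurs at least once, and let $\mathcal L(a)$ be the result of replacing every wildcard by $a$. The points $\mathcal L(1),\dots,\mathcal L(m)$ form a combinatorial line in $[m]^n$. Much of Ramsey theory, including van der Waerden's theorem and its multidimensional form, rests on the following fact~\cite{HJ63}.

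\begin{HJ}
If $n$ is sufficiently large in terms of $m$ and $r$, then every $r$-colouring of $[m]^n$ is constant on some combinatorial line.
\end{HJ}

Write $HJ(m,r)$ for the least such $n$. Shelah's primitive recursive bound~\cite{S88} uses one application of the tower function for each letter. For van der Waerden's theorem, Gowers~\cite{G01} showed that a fixed number of exponentials suffices. For the Hales--Jewett theorem, bounds of that kind have been confined to at most three letters. Conlon~\cite{C18} proved that $HJ(3,r)\le 2^{2^{cr}}$, and Bhangale, Khot, Liu and Minzer~\cite{BKLM2} proved the density version for three letters with four exponentials. For four letters there are good numerical bounds when $r=2$~\cite{L16,M26}, but the best general bound, also from~\cite{C18}, is a tower of height $O(r)$. We reduce the height to three.

\begin{theorem}\label{main}
There is an absolute constant $c$ such that
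\[HJ(4,r)\le 2^{2^{2^{cr}}}.\]
\end{theorem}

Colouring a word by its numbers of ones, twos and threes, we recover the triple exponential bound of Jaber, Liu, Lovett, Ostuni and Sawhney~\cite{JLLOS} for monochromatic corners in $[n]^3$. They obtained it by feeding their quasipolynomial corners theorem into an argument of Graham and Solymosi~\cite{GS06}. In the same spirit, we feed the following counting statement into Conlon's one-sided cube lemma.

\begin{theorem}\label{count}
There is a constant $C$ such that, if $0<\delta\le1/3$ and $n\ge\exp(\log^C(1/\delta))$, then there is a random line in $[3]^n$ which lies in any given set of density at least $\delta$ with probability at least $\exp(-\log^C(1/\delta))$.
\end{theorem}

It is the probability that matters here. If we knew only that dense sets contain a line once $n\ge n_0$, averaging would give a probability exponentially small in $n_0$. We apply the theorem $r$ times in succession, so this would lead back to a tower even if $n_0$ were quasipolynomial.

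The proof of Theorem~\ref{count} is a density increment argument relative to three functions, each depending only on the positions of one letter (compare~\cite{P12}). The use of three such functions, their asymmetric treatment and the idea of relative sifting come from~\cite{JLLOS}, which builds on~\cite{KM23,KLM24}. As the cube is not a group, we build one locally, using a polynomial inverse theorem for the swap norm of~\cite{BKLM1}. The pseudorandomness we need is obtained by maximising a single potential.

\section{The proof}

\subsection{From three letters to four}

We first deduce Theorem~\ref{main} from Theorem~\ref{count}. Let $r\ge2$ and fix an $r$-colouring of $[4]^{rn}$. Every line $\mathcal L$ in $[3]^n$ has a fourth point $\mathcal L(4)\in[4]^n$. Call a tuple $(\mathcal L_{j+1},\dots,\mathcal L_r)$ of lines in $[3]^n$ \emph{good} for a word $w\in[3]^{jn}$ if, for each $i>j$ and all $a_{i+1},\dots,a_r\in[4]$, the colour of
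\[w\,\mathcal L_{j+1}(1)\cdots\mathcal L_{i-1}(1)\,\mathcal L_i(a)\,\mathcal L_{i+1}(a_{i+1})\cdots\mathcal L_r(a_r)\]
is the same for $a=1,2,3$. By downward induction on $j$, we construct a random tuple which is good for any given $w$ with probability at least $\delta_j$, starting from $\delta_r=1$.

Suppose that this has been done for $j$, and let $w\in[3]^{(j-1)n}$. With probability at least $\delta_j/2$, the tuple is good for $wx$ for at least a $\delta_j/2$ proportion of the words $x\in[3]^n$. Classify these $x$ by the colours of all the words $wx\mathcal L_{j+1}(a_{j+1})\cdots\mathcal L_r(a_r)$. Some class has density at least $\delta=\delta_j/(2r^{4^r})$. Let $\mathcal L_j$ be an independent copy of the random line from Theorem~\ref{count} for this $\delta$. If $\mathcal L_j$ lies in that class, then the extended tuple is good for $w$. We may therefore take
\[\delta_{j-1}=\tfrac12\delta_j\exp\big(-\log^C(2r^{4^r}/\delta_j)\big).\]
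Thus $\log(1/\delta_0)\le2^{2^{O(r)}}$, and some $n\le 2^{2^{2^{O(r)}}}$ is large enough for every step.

Fix a good tuple for the empty word and put
\[x_q=\mathcal L_1(1)\cdots\mathcal L_q(1)\mathcal L_{q+1}(4)\cdots\mathcal L_r(4)\qquad(0\le q\le r).\]
Two of these words, $x_q$ and $x_{q'}$ with $q<q'$, have the same colour. For $a=2,3$, change the wildcard letter of $x_{q'}$ from $1$ to $a$ in blocks $q',q'-1,\dots,q+1$, in that order. No step changes the colour. The two resulting words, together with $x_q$ and $x_{q'}$, form a monochromatic line.

\subsection{Random sets}

It remains to prove Theorem~\ref{count}, for which we may assume that $\delta$ is small. The notation $o(1)$ and the phrase `with high probability' refer to $\delta\to0$, and we omit floors. Put
\[L=\log(1/\delta),\quad \eps=1/\log L,\quad \eta=L^{-2},\quad\kappa=L^{-8},\quad M=\exp(L^{12}),\quad \ell_*=L^{34}.\]
Then choose
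\[\tau\gg e^{-D}\gg\rho\gg\beta\gg\xi\gg\gamma,\]
each of the form $\exp(-L^{C'})$, where the constant $C'$ is sufficiently large in terms of the preceding ones. For $0\le\ell<\ell_*$, let $N_\ell=\gamma^{\ell-\ell_*}$, and write $N=N_0=\exp(L^{O(1)})$.

A quantity is \emph{negligible} if it is $\rho^{\Omega(1)}$ and \emph{tiny} if it is $\gamma^{\Omega(1)}$. Negligible errors absorb factors of $e^{O(D)}$ and $\tau^{-O(\ell_*)}$, while tiny errors absorb factors of $\xi^{-O(1)}$. Distances between laws are measured in total variation.

\begin{lemma}\label{dec}
Let $x$ be a uniformly random partition of a set of size $m\le N$ into parts of prescribed sizes. Let $y$ be a tuple of disjoint sets of prescribed sizes, each chosen uniformly inside a prescribed part, which together occupy a tiny proportion of every part. If $f(x)$ and $g(y)$ take at most $\exp(\xi^{-O(1)})$ values, then their joint law is within a tiny distance of the product of their laws.
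\end{lemma}

\begin{proof}
Let $\lambda$ be the tiny bound on the proportions, and let $e^H\ge m+1$ bound the numbers of values. Take $T=\lambda^{-1/4}$ disjoint copies $y_1,\dots,y_T$ of $y$. If we forget $x$, they are uniformly placed.

Given $g(y_T)$, the union $S$ of the sets in $y_T$ has, on average, relative entropy at most $2H$ with respect to the product measure of the same density. Generate the other tuples by scanning the ground set in random order and skipping $S$. Except with probability $O(\lambda)$, this inspects only the first $2T\lambda m$ elements. By Shearer's inequality, the trace of $S$ on these elements has average relative entropy $O(T\lambda H)$. Under the product measure, the other tuples would be uniformly placed. Hence, by Pinsker's inequality, $g(y_T)$ is within $O(\sqrt{T\lambda H})$ of being independent of them.

It follows that $g(y_1),\dots,g(y_T)$ are within $O(\lambda^{1/8}\sqrt H)$ of being mutually independent. For independent variables, the mutual informations with $f(x)$ sum to at most $H$. Another application of Pinsker's inequality completes the proof.
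\end{proof}

By rounding, the lemma applies to bounded functions. It then says that $\E[f\mid y]$ and $\E[g\mid x]$ are constant up to a tiny error in $L^1$. It also implies that bounded functions of disjoint small random sets are almost independent.

A \emph{plain set of level $\ell$} in a given ground set has size uniform in $[N_\ell]$ and is uniform given its size. Deeper levels, that is, larger $\ell$, give smaller sets. We ignore the tiny probability that the size is below $\gamma^{1/2}N_\ell$. The ground set will always be larger than $N_\ell$ by a factor of $\gamma^{-\Omega(1)}$.

A system of $d\le \ell_*D$ \emph{frequencies} is a map $\theta$ from the coordinates to $(\Z/N^2\Z)^d$, extended additively to sets. Let $|\theta(s)|$ be the sum of the distances from the entries of $\theta(s)/N^2$ to the nearest integer. A \emph{Bohr set of level $\ell$} is a random set whose law is the plain law reweighted by
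\[w(s)=\exp(-\rho^{-\ell}|\theta(s)|).\]
We have $\E w\ge\beta$. Indeed, cut the torus into $B=\lceil d\rho^{-\ell}\rceil^d$ equal cubes and consider the first $N_\ell+1$ initial segments of a random ordering. At least $N_\ell^2/4B$ pairs of them land in a common cube, so $\E w\ge1/(4eB)$.

When boundedly many Bohr sets are chosen in succession, Lemma~\ref{dec} shows that each normalising factor is constant up to a tiny error. Their joint law is therefore, up to a tiny error, the plain law weighted by the product of the weights, and it has density $\beta^{-O(1)}$. We will use the following consequence repeatedly.

\medskip
\noindent\emph{Absorption. Suppose that boundedly many disjoint Bohr sets of level $\ell$ are modified by inserting or deleting boundedly many Bohr sets of deeper levels, whose frequencies extend $\theta$, in such a way that they remain disjoint. Then their joint law changes negligibly.}
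\medskip

To see this, note that the law of the plain sizes changes by a tiny amount. Each deeper set $t$ has $|\theta(t)|\le\rho^{\ell+1}\log N$, except with tiny probability, so the weights of the large sets change by a factor of $1+O(\rho^{1/2})$. Finally, by Lemma~\ref{dec}, the weights of the deeper sets average to a constant given the modified large sets.

\subsection{Building a group}

Give $\{0,1\}^\Omega$ a product measure. A \emph{phase} is a function $\prod_i\chi_i(x_i)$ with $|\chi_i|=1$. For a function $f$ and $R\subseteq\Omega$, let $\Gamma_R=\Gamma_R(f)$ be the partial trace of the operator $e\mapsto\ip ef f$ over the coordinates outside $R$. We regard it as acting on the coordinates in $R$. If $g$ and $h$ are bounded by $1$ and depend on the coordinates inside and outside $R$, respectively, then Cauchy--Schwarz gives
\begin{equation}\label{cs}
|\E fgh|^4\le\tr\Gamma_R^2.
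\end{equation}
The average of $\tr\Gamma_R^2$ over $R$ is the quantity behind both the swap norm~\cite{BKLM1} and the product test~\cite{HM13}. We call a set \emph{$a$-random} if it contains each element independently with probability $a$.

\begin{lemma}\label{inv}
Suppose that $|f|\le1$ and $\E_R\tr\Gamma_R^2\ge\xi^8$, where $R$ is $a$-random and $\xi\gamma\le a\le1/2$. Then there is a phase $\chi$ such that the part of $\bar\chi f$ of degree at most $\gamma^{-O(1)}$ has $L^2$ norm at least $\xi^{O(1)}$.
\end{lemma}

\begin{proof}
Put $\lambda=\xi^8$. On the tensor square of $L^2$, consider the commuting involutions which swap the two copies of a coordinate. Let $\Pi_T$ project onto the space where exactly those indexed by $T$ act as $-1$. For every $e$,
\[\ip e{\Gamma_Re}=\sum_T(-1)^{|T\cap R|}\|\Pi_T(e\otimes f)\|^2.\]
The weights $m(T)=\|\Pi_T(f\otimes f)\|^2$ sum to at most $1$, and $\sum m(T)(1-2a)^{|T|}\ge\lambda$. Hence, the sets with $|T|\le d_0:=1/(a\lambda)$ have weight at least $\lambda/2$. Partition $\Omega$ at random into $k=d_0\lambda^{-8}$ classes. By Markov's inequality, we can fix a partition in which at least half of the classes $K$ satisfy
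\begin{equation}\label{goodK}
\sum_{T\cap K=\emptyset,\ |T|\le d_0}m(T)\ge\lambda/4,\qquad\sum_{T\cap K=\emptyset}m(T)|T|\le4k.
\end{equation}

Fix such a $K$. We first find a suitable phase on $\Omega\setminus K$. Put $\lambda_1=\lambda^3/10^6$ and $b=\lambda_1^4/k$. Define $G$ by $\ip e{Ge}=\sum_{T\cap K=\emptyset}\|\Pi_T(e\otimes f)\|^2$, and let $G'=\E_J\Gamma_J$, where $J$ is a $b$-random subset of $\Omega\setminus K$. These positive operators act on $K$ and $\Omega\setminus K$, respectively, so they commute. If $Q$ is the sum of the $\Pi_T$ appearing in the first sum in~\eqref{goodK}, then
\[\|Q(e\otimes f)\|^2\le\min\{\ip e{Ge},2\ip e{G'e}\}.\]
Split $f=f_1+f_2+f_3$ spectrally, with $G<\lambda/100$ on $f_1$, with $G'<\lambda/100$ on $f_2$ and with both at least $\lambda/100$ on $f_3$. Then $\sqrt\lambda/2\le\|Q(f\otimes f)\|\le\sqrt\lambda/4+\|f_3\|$. Therefore, $\ip f{GG'f}\ge\lambda_1$.

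The projection onto the symmetric square of $\mathbb C^2$ is three times the average of the projections onto $\phi\otimes\phi$ over unit vectors $\phi$. So let $\phi$ now be a product of independent random unit vectors, one for each element of $K$, and let $f_\phi$ be the contraction of $f$ against $\phi$. Write $g=f_\phi/\|f_\phi\|$. The measure $3^{|K|}\|f_\phi\|^4\,d\phi$ has mass at most $1$ and, with respect to it,
\[\int\ip g{G'g}=\ip f{GG'f},\qquad\int\sum_{i\notin K}\big(1-\tr\Gamma_{\{i\}}(g)^2\big)=2\sum_{T\cap K=\emptyset}m(T)|T|.\]
We may therefore fix $g$ with $\ip g{G'g}\ge\lambda_1/2$ and $\sum_i(1-\tr\Gamma_{\{i\}}(g)^2)\le16k/\lambda_1$.

Let $\psi_i$ be a top unit eigenvector of $\Gamma_{\{i\}}(g)$, and let $P_J^\psi$ project the coordinates in $J$ onto $\bigotimes_{i\in J}\psi_i$. A union bound gives $\E_J\|g-P_J^\psi g\|^2\le16bk/\lambda_1$. Since $\ip g{\Gamma_Jg}\le\|P_J^\psi f\|^2+2\|g-P_J^\psi g\|$, we obtain
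\begin{equation}\label{proj}
\E_J\|P_J^\psi f\|^2\ge\lambda_1/4.
\end{equation}
As $|f|\le1$, we also have $\|P_J^\psi f\|\le\prod_{i\in J}\|\psi_i\|_1$. Hence, $\sum_i(1-\|\psi_i\|_1^2)\le b^{-1}\log(4/\lambda_1)$.

Write $\psi_i=\chi_i|\psi_i|$ with $|\chi_i|=1$, so that $\ip{\psi_i}{\chi_i}=\|\psi_i\|_1$. Lower the density of $J$ to $b'=b\lambda_1^3$, which can only increase the left side of~\eqref{proj}. Now $\E_J\|P_J^\psi-P_J^\chi\|^2\le\lambda_1^3\log(4/\lambda_1)$, so
\[\lambda_1/8\le\E_J\|P_J^\chi f\|^2=\sum_S|\widehat{\bar\chi f}(S)|^2(1-b')^{|S\setminus K|}.\]
Thus $\|P_Kf\|^2\ge\lambda_1/16$, where $P_K$ projects onto $\chi$ times the functions of degree at most $d=\log(16/\lambda_1)/b'$ in the coordinates outside $K$.

Finally, the average of $P_Kf$ over the classes satisfying~\eqref{goodK} has norm at least $\lambda_1/16$. So two distinct classes have $|\ip{P_Kf}{P_{K'}f}|\ge\lambda_1^2/512$. Let $P'$ act on the coordinates in $K$ by projecting onto the phase belonging to $K'$ times the functions of degree at most $d$. Then $P'P_{K'}=P_{K'}$, so $\|P'P_Kf\|\ge\lambda_1^2/512$. The range of $P'P_K$ consists of a single phase times functions of degree at most $2d$, as required.
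\end{proof}

\begin{lemma}\label{str}
There is a constant $C_1$ with the following property. Let $N_{\ell-1}/2\le|\Omega|\le N_{\ell-1}$, and let $u,v,s$ be disjoint plain sets in $\Omega$, with $u,v$ of level $\ell$ and $s$ of level at least $\ell+C_1$. For any functions $Y,Z$ bounded by $1$, there is an additive map $\varphi$ from sets to $(\Z/N^2\Z)^h$, with $h\le\xi^{-O(1)}$, such that
\[\E\, g(u,s)Y(v)Z(u\cup s\cup v)=O(\xi)\]
whenever $|g|\le1$ and $\E[g\mid u,\varphi(s)]=0$.
\end{lemma}

\begin{proof}
Write $x=u\cup s$. Choose $p,q,p'$ independently and uniformly, each between $0$ and the maximum density of $u,v,s$, respectively. Put each element independently into $s,u,v$ with probabilities $p',p-p',q$. A multinomial law with uniformly random parameters is uniform, so this reproduces the plain law up to a tiny boundary error. Set $g=0$ outside the original range of sizes. At a cost of $O(\xi)$, assume that $p,q\ge\xi\gamma$.

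Fix $q$. Let $\mathcal D$ be the closed convex hull of the functions $v\mapsto\E[X(x)Z'(x\cup v)\mid v]$, over all $p$ and all complex $X,Z'$ bounded by $1$. We can generate $x$ as $R\setminus v$, where $R$ is $p/(1-q)$-random and independent of $v$. Given $R$, the set $x$ depends only on $v\cap R$, and $x\cup v$ only on $v\setminus R$. If $F\in\mathcal D$ has $\|F\|_2\ge\xi$, then expanding one copy of $F$ in $\ip FF$ and using~\eqref{cs} shows that Lemma~\ref{inv} applies to $F$.

By the minimax theorem, as in~\cite{G10}, there is consequently a function $Y'$ with $|\ip{Y-Y'}F|\le\xi$ for all $F\in\mathcal D$, which is a combination, with total coefficient $\xi^{-O(1)}$, of functions $\chi H$. Here $\chi$ is a phase with $\chi(\emptyset)=1$, $\|H\|_2\le1$ and $\deg H\le d=\gamma^{-O(1)}$. For every $p$, the function $\E[Y(v)Z(x\cup v)\mid x]$ is then within $\xi$ in $L^1$ of the corresponding combination of the functions $\bar\chi(x)H'(p,x)$, where
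\[H'(p,x)=\E[H(v)\,(\chi Z)(x\cup v)\mid x].\]

Now generate $v$ as $R\setminus x$, where $R$ is $q/(1-p)$-random. Given $R$, the function being averaged has degree at most $d$ in the coordinates of $x$ lying in $R$. For a suitable $d'=\gamma^{-O(1)}$, any set of size more than $d'$ meets $R$ in more than $d$ elements, except with probability $\gamma^2$. So the part of $H'$ of degree more than $d'$ has norm at most $\gamma$. The squared correlation between the indicators of $x$ and $u$ at a coordinate is at least $1-2p'/p$. Hence, if $C_1$ is large, $H'$ is within $O(\gamma)$ in $L^2$ of a function of $(p,p',u)$.

Average over $q$ and sample $\xi^{-O(1)}$ terms of the resulting combination. This approximates it to within $\xi$ in $L^2$, jointly in $p$ and $x$. Round the factors of the sampled phases to $N^2$th roots of unity, and let $\varphi$ record these phases and the size of a set. Up to a tiny error, each sampled term is a function of $(p,p',u,\varphi(s))$, and every such function is orthogonal to $g$.
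\end{proof}

\subsection{Spread functions}

The next lemma combines the sifting of Kelley and Meka~\cite{KM23} with the almost-periodicity method of Croot and Sisask~\cite{CS10}, Chang~\cite{Ch02} and Sanders~\cite{Sa12}. We need it for general almost invariant measures, so we include the proof. Call $t$ a \emph{period} of $\nu$ if $\|\nu(\cdot+t)-\nu\|_1\le\rho^{1/4}$.

\begin{lemma}\label{grp}
Let $\nu_1,\dots,\nu_4$ be probability measures on a finite abelian group $G$ with $\E_{t\sim\nu_j}\|\nu_i(\cdot+t)-\nu_i\|_1=O(\rho^{1/2})$ for $i<j$. Suppose that $Z:G\to[0,M]$ and $f,g:G\to[0,1]$ satisfy
\[\E_{x\sim\nu_1,\,y\sim\nu_2}f(x)g(y)\big(Z(x+y)-1-\eps\big)\ge\tau/2.\]
Then there are at most $D$ characters and a probability density $\psi\le e^D$ with respect to $\nu_1$ such that $\E_{x\sim\nu_1}\psi(x)Z(x+t)\ge1+\eps/8$ for every common period $t$ of $\nu_1$ and $\nu_4$ at which these characters are within $\rho^{1/2}$ of $1$.
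\end{lemma}

\begin{proof}
After discarding a negligible part of each measure, we may assume that every element of the support of $\nu_j$ moves $\nu_i$ negligibly when $i<j$. All expectations and norms in $x$ refer to $\nu_1$.

Rescale $g$ to have mean $1$, so that $g\le2M/\tau$, and put $F(x)=\E_yg(y)Z(x+y)$. Then $F\ge1+\eps$ with probability at least $\tau/2M$. Let $B=\{F<1+\eps/2\}$. For some $p=O(\eps^{-1}\log(M/\tau))$, we have $\E F^p(\eps/100-1_B)\ge2$. Expand the power and substitute $y_i+b$ for $y_i$ and $x-b$ for $x$, where $b\sim\nu_3$. We can then fix $y_1,\dots,y_p$ so that
\[\E_{x,b}\prod_iZ(x+y_i)\prod_ig(y_i+b)\,\big(\eps/100-1_B(x-b)\big)\ge1.\]
Normalising the two products gives densities $\psi_1,\psi_3\le e^P$ with respect to $\nu_1,\nu_3$, where $P=O(p\log(M/\tau))$. The function $H(x)=\E_b\psi_3(b)1_B(x-b)$ satisfies $\E\psi_1H\le\eps/100$.

Put $\eps'=\eps/(3000P)$. For some $k=O(P/\eps'^2)$, Hoeffding's inequality shows that $k$ independent samples $b_i$ from $\psi_3\nu_3$ satisfy $\|H-k^{-1}\sum_i1_B(\cdot-b_i)\|_P\le\eps'$ with probability at least $1/2$. The successful tuples have $\nu_3^k$-measure at least $e^{-kP}/2$. By almost invariance and averaging, there are $c_1,\dots,c_k$ and a set $T$ with $\nu_4(T)\ge e^{-kP}/4$ such that $(c_i-t)_i$ is successful for each $t\in T$. Hence, $\|H(\cdot+t-t')-H\|_P\le3\eps'$ for $t,t'\in T$.

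Let $\nu$ be $\nu_4$ conditioned on $T$, and let $H'$ be the average of the translates of $H$ by a sum of $3P$ independent differences $t-t'$ drawn from $\nu$. Then $\|H'-H\|_P\le\eps/100$, so H\"older's inequality gives $\E\psi_1H'\le\eps/25$. Moreover, applying Plancherel's theorem to $\sqrt{\nu_1}H$, we see that for each period $t$ of $\nu_1$, up to a negligible error,
\begin{equation}\label{planch}
\|H'(\cdot+t)-H'\|_2\le\max_\chi|\chi(t)-1|\,|\hat\nu(\chi)|^{6P}.
\end{equation}

Among the characters with $|\hat\nu(\chi)|\ge1/2$, choose a maximal set $\Sigma$ of size at most $D$ such that $|\hat\nu_4|\le3^{-D}$ on every product of its members with exponents in $\{0,\pm1\}$, not all zero. For suitable unimodular $\omega_\chi$, the Riesz product $R=\prod_{\chi\in\Sigma}(1+\frac14\operatorname{Re}\omega_\chi\chi)$ satisfies $\E_\nu\log R\ge|\Sigma|/16$, while $\E_{\nu_4}R\le2$. By Jensen's inequality, $|\Sigma|\le16\log(2/\nu_4(T))<D$.

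By maximality, every $\chi$ with $|\hat\nu(\chi)|\ge1/2$ is a product of members of $\Sigma$, with exponents in $\{0,\pm1\}$, and a character at which $|\hat\nu_4|>3^{-D}$. The latter is negligibly far from $1$ at any period of $\nu_4$. So, for $t$ as in the statement, the right side of~\eqref{planch} is at most $2^{1-6P}$, and $\E\psi_1(x)H'(x+t)\le\eps/20$. Unwinding the definitions, the average of $Z(x+t+\sigma-b+y)$ is at least $(1+\eps/2)(1-\eps/20)$, where $x,b,y$ are weighted by $\psi_1,\psi_3,g$ and $\sigma$ is the sum of differences. We take $\psi$ to be the corresponding average of translates of $\psi_1$, renormalised by a negligible amount.
\end{proof}

Now fix $\ell$, a set $\Omega$ with $N_{\ell-1}/2\le|\Omega|\le N_{\ell-1}$ and frequencies $\theta$. Put $\ell'=\ell+C_1+10$. A random \emph{site} $(U,F)$ consists of a plain set $U$ of level $\ell$ and a uniformly random set $F$ of size $N_{\ell'-1}$, which lies inside $U$ or outside $U$ with equal probability. A \emph{cell} $c$ is a site together with an extension $\theta'$ of $\theta$ by at most $D$ frequencies. Write $X(c)=\E X(U\sd t)$, where $t\subseteq F$ is a Bohr set of level $\ell'$ for $\theta'$. We say that $X:2^\Omega\to[0,M]$ is \emph{spread} if
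\[\E_{(U,F)}\max_{\theta'}\,(X(c)-1)_+\le\xi.\]

\begin{lemma}\label{bog}
Let $X$ be spread, let $U$ be a plain set of level $\ell$, and let $\Omega'$ be a uniformly random subset of $U$, or of $\Omega\setminus U$, of a given size between $N_{\ell+2}/2$ and $N_{\ell+2}$. With probability at least $1-\xi^{1/2}$, all $f,g:2^{\Omega'}\to[0,1]$ satisfy
\[\E f(u)g(v)\big(X(U\sd(u\cup v))-1-\eps\big)\le\tau,\]
where $u,v$ are disjoint Bohr sets of level $\ell+3$ in $\Omega'$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $\varphi$ be an additive map to $G=(\Z/N^2\Z)^h$ with $h\le\xi^{-O(1)}$. Let $s,s'$ be disjoint plain sets, with $s'$ of deeper level, and let $x,y$ be independent copies of $\varphi(s),\varphi(s')$. Up to a tiny error, $z=s\cup s'$ has the law of $s$, and $s'$ is a small random subset of it. By Lemma~\ref{dec}, both $(\varphi(s),\varphi(s'))$ and $(\varphi(z),\varphi(s'))$ are within a tiny distance of $(x,y)$. Hence, so is $(x+y,y)$. That is, the law of $x$ is almost invariant under a typical $y$. Moreover, for bounded $\Psi$ and $Z$, with $\bar Z(x)=\E[Z(s)\mid\varphi(s)=x]$, we have
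\begin{equation}\label{transfer}
\E\,\Psi(\varphi(s),\varphi(s'))Z(s\cup s')=\E\,\Psi(x,y)\bar Z(x+y)
\end{equation}
up to a tiny error. Indeed, take $\gamma^{-1/4}$ disjoint copies $s_i'$ of $s'$ in $z$. For $i\ne j$, the variables $\varphi(z),\varphi(s_i'),\varphi(s_j')$ are almost independent. By a second moment calculation, the average of $\Psi(\varphi(z)-\varphi(s_i'),\varphi(s_i'))$ over $i$ is close to $\E_y\Psi(\varphi(z)-y,y)$. This is a function of $\varphi(z)$, so we may replace $Z$ by $\bar Z$, and almost invariance gives~\eqref{transfer}.

Suppose now that the conclusion fails for $U,\Omega',f,g$, and put $Z(y)=X(U\sd y)$. Let $s_j$ denote a Bohr set of level $\ell+3+C_1+j$. By absorption, we may replace $u,v$ by $u\cup s_1,v\cup s_2$. Apply Lemma~\ref{str} to each of these in turn, absorbing the weights into the functions and including $\theta$ in $\varphi$. This lets us replace $f$ and $g$ by conditional expectations, which are $[0,1]$-valued functions of $(u,\varphi(s_1))$ and $(v,\varphi(s_2))$, at a cost of $\xi\beta^{-O(1)}$.

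For an $\Omega(\tau/M)$ proportion of the pairs $(u,v)$, the resulting expectation over $s_1,s_2$ is at least $3\tau/4$. Fix such a pair and let $\nu_j$ be the law of $\varphi(s_j)$ in $\Omega'\setminus(u\cup v)$, for $1\le j\le4$. The Bohr weights are functions of $\varphi$, and they change by a factor of $1+O(\rho^{1/2})$ under typical deeper shifts. So our observation and~\eqref{transfer} verify the hypotheses of Lemma~\ref{grp} for the conditional expectation of $Z(u\cup v\cup s_1)$.

Extend $\theta$ to $\theta'$ by composing the resulting characters with $\varphi$. If $t$ is a Bohr set of level $\ell'$ for $\theta'$, then $\varphi(t)$ satisfies the conditions in Lemma~\ref{grp} except with negligible probability. Using~\eqref{transfer} again,
\[\E\,\psi(\varphi(s_1))Z(u\cup v\cup s_1\cup t)\ge1+\eps/10.\]
By Lemma~\ref{dec}, we may draw $t$ inside a random set $F$ of size $N_{\ell'-1}$. Since $\psi\le e^D$, the expectation of $\max_{\theta'}(X(c)-1)_+$ at the site $(U\sd(u\cup v\cup s_1),F)$ is at least $\beta^{O(1)}$, even when $u,v,s_1$ are plain. But when $U$ and $\Omega'$ are random too, this is a random site up to a tiny error. Markov's inequality now gives the lemma.
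\end{proof}

\subsection{Counting triangles}

The first half of the next proof is a form of the relative sifting in~\cite{JLLOS}, and the second half follows~\cite{KLM24}. We write $|E|$ for the measure of a set and $g(E\times E')$ for $\E g1_{E\times E'}$.

\begin{lemma}\label{tri}
Let $f,g,h$ be non-negative functions on the products $\mathcal X\times\mathcal Y$, $\mathcal X\times\mathcal Z$, $\mathcal Y\times\mathcal Z$ of finite probability spaces, and let $p\in[L,L^{13}]$ be even. Suppose that $f\le e^p$ and that both marginals of $f$ are within $o(1)$ of $1$ in $L^1$. Suppose also that $g\le M^2$, $\E g\ge1-o(1)$ and, for all $E,E'$,
\begin{align}
g(E\times E')&\le\delta^{-2}|E||E'|+\tau^{1/2},\label{ra}\\
g(E\times E')&\le(1+o(1))|E|(|E'|+\delta^3)+\exp(-pL^3),\label{rb}
\end{align}
and that the same holds for $h$. Then $\E fgh\ge1-o(1)$.
\end{lemma}

\begin{proof}
By linearity,~\eqref{ra} and~\eqref{rb} extend from indicators to $[0,1]$-valued functions. Let $\eps_1=o(1)$ exceed $\eps$ and all the $o(1)$ terms in the hypotheses. Put $K=\delta^{-2}$, $j=p/\eps_1$ and $k=jL/\eps_1$. Write $g_x=g(x,\cdot)$ and $m_i=\E\ip{g_x}{g_{x'}}^i$. We first show that $m_j^{1/j}\le1+O(\eps_1)$. By log-convexity, $m_j\ge m_1^j\ge2^{-j}$ and it suffices to bound $m_{j+1}/m_j$.

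For $z\in\mathcal Z^j$, put
\[G(x,z)=\prod_ig(x,z_i),\qquad F(z)=\E_xG(x,z),\qquad v_z=\E_xG(x,z)g_x/F(z).\]
Then $m_j=\E F^2$ and $m_{j+1}=\E F^2\|v_z\|_2^2$. If $F(z)\ge\tau^{1/4}$, then~\eqref{ra} shows that $v_z\le2K$ outside a set of measure $\tau^{1/5}$. So truncating $v_z$ at $2K$ changes $m_{j+1}$ by $\tau^{\Omega(1)}$. Let $w_z$ be the truncation, divided by its $L^2$ norm if that exceeds $1$. By Cauchy--Schwarz,
\begin{equation}\label{ratio}
\frac{m_{j+1}}{m_j}\le\E_{x,z}\frac{FG}{m_j}\max(1,\ip{g_x}{w_z})^2+\tau^{\Omega(1)}.
\end{equation}

For each $z$, the set of $x$ with $\ip{g_x}{w_z}>1+3\eps_1$ has measure at most $2K\exp(-pL^3)/\eps_1$, by~\eqref{rb}. The set with $\ip{g_x}{w_z}>2K$ has measure at most $2\tau^{1/2}$, by~\eqref{ra}. Thus $\E_x\ip{g_x}{w_z}^k\le2(1+3\eps_1)^k$. Now expand the $k$th power in $\E FG\ip{g_x}{w_z}^k$. When all variables other than $x$ and $z_i$ are fixed, the coefficient of $g(x,z_i)$ is a non-negative function of $x$ times a non-negative function of $z_i$. By~\eqref{ra}, we may therefore replace the factors of $G$ by $K$ one at a time. Similarly, $\E F\le K^j+\tau^{\Omega(1)}$. Hence,
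\[\E FG\ip{g_x}{w_z}^k\le3K^{2j}(1+3\eps_1)^k.\]
Since $FG/m_j$ is a probability density, H\"older's inequality bounds~\eqref{ratio} by $1+O(\eps_1)$, as claimed.

In particular, $\E_x(\E g_x)^2\le m_2^{1/2}\le1+O(\eps_1)$. So all but $o(1)$ of the rows have mean at least $1-\eps_2$, where $\eps_2=\eps_1^{1/3}$. Keep only these rows and rescale them to have mean $1$, and do the same for $h$. This discards $o(1)$ of the mass of $f$. The kernel $P=\ip{g_x-1}{g_{x'}-1}$ has non-negative moments, so, with $j'=p/\eps_2\le j$,
\[\eps_2^{-p}\,\E P^p\le\binom{j'}p\E P^p\le\E(1+P)^{j'}\le(1+O(\eps_2))^{j'}=e^{O(p)}.\]
Thus $\|P\|_p=O(\eps_2)$, and likewise for $h$. Expanding the $p$th power and applying Cauchy--Schwarz gives $\|\ip{g_x}{h_y}-1\|_p=O(\eps_2)$. As $\|f\|_{p/(p-1)}=O(1)$, H\"older's inequality completes the proof.
\end{proof}

Disjoint random sets do not form a product space, so we will apply Lemma~\ref{tri} to samples of $T=\gamma^{-1/4}$ sets. By Lemma~\ref{dec} and the second moment method, sample averages of a fixed bounded function, including its row and column averages, are close to the true averages. For maxima over rectangles, we adapt an argument from~\cite{AFKK}.

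\begin{lemma}\label{samp}
Let $u_1,v_1,\dots,u_T,v_T$ be disjoint plain sets of level $\ell$ in a set $F$ of size $N_{\ell-1}$. There is a random set $\Omega'\subseteq F$, of size at least $|F|/2$ and with permutation-invariant law, such that, for every bounded $K$ and up to a tiny error,
\[\E\max_{x,y\in\{0,1\}^T}\frac1{T^2}\sum_{i,j}K(u_i,x_i,v_j,y_j)\le\E_{\Omega'}\max_{E,E'}\E_{u,v}K(u,1_E(u),v,1_{E'}(v)).\]
Here $E,E'$ are families of sets and $u,v$ are disjoint plain sets of level $\ell$ in $\Omega'$.
\end{lemma}

\begin{proof}
Put $k=\sqrt T$ and choose an optimal pair $(x,y)$ at random. Replace each $x_i$ by its best response to the first $k$ columns, and then each $y_j$ by its best response to the first $k$ rows. By exchangeability, these columns and rows are random samples, so the expected loss is $O(k^{-1/2})$. The labels now come from families $E,E'$ determined by the first $k$ pairs of sets and $k$ further bits. All pairs $(i,j)$ with $i,j>k$ contribute equally in expectation, so we may take $i=j$ uniform in $(k,T]$. Given the earlier pairs, the mutual information between the bits and $(u_i,v_i)$ is $O(k/T)$ on average, by the chain rule. Let $\Omega'$ be the complement of the earlier pairs and apply Pinsker's inequality.
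\end{proof}

\subsection{An extremal configuration}

A \emph{box} of level $\ell$ consists of a subcube of $[3]^n$ whose set $\Omega$ of free coordinates has size between $N_{\ell-1}/2$ and $N_{\ell-1}$, a default letter, and at most $\ell D$ frequencies. We identify it with the law of the following random point: two disjoint Bohr sets of level $\ell$ in $\Omega$ receive the two other letters, and the rest of $\Omega$ receives the default letter. We write $U,V,W$ for the sets of free coordinates carrying $1,2,3$.

A \emph{frame} of depth $k>\ell$ consists of a random point $x$ of the box, a Bohr set $I$ of level $k$ inside a prescribed one of $U,V,W$, and a uniformly random set $F\subseteq I$ of size $N_{k+1}$. Its $i$th \emph{face} is the box of level $k+2$ with the same frequencies, free set $F$ and default letter $i$, which has the letter $i$ on $I\setminus F$ and agrees with $x$ outside $I$. By absorption, the average of the $i$th faces is the original box, up to a negligible error.

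Fix $A\subseteq[3]^n$ of density at least $\delta$, and identify it with its indicator function. Classify the lines in the subcube of a box by their numbers of ones, twos, threes and wildcards. Let $\Lambda$ be the sum, over all classes, of the proportion of lines in the class that lie in $A$. A box of level $\ell$ is \emph{poor} if $\Lambda\le N^{2(\ell-\ell_*)}$. Passing to a random subcube with permutation-invariant law does not increase $\Lambda$ on average. Every random subcube below has density at most $N$ with respect to such a law. So the deeper boxes that we form inside a poor box are poor, except with probability $1/N$, and we discard the exceptions without comment.

Let $n\ge N^3$. The random line in Theorem~\ref{count} is defined by choosing $N$ free coordinates, the letters on the other coordinates, a class, and a line in that class, all uniformly. Suppose, for a contradiction, that it lies in $A$ with probability less than $N^{-2\ell_*-4}$. Consider the box of level $1$ on this subcube with default letter $3$ and no frequencies. It is poor except with probability $N^{-2}$. Its average is within $O(N/\sqrt n)$ of the uniform measure, as can be seen by comparing the laws of the letter counts. Hence, $\E A\ge\delta/2$ on some poor box of level $1$.

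A \emph{configuration} of level $\ell$ is a poor box $\mu$ of level $\ell$ with default letter $3$, together with $[0,1]$-valued functions $X(U),Y(V),Z(W)$ such that $\E AXYZ\ge\tau^\ell$. Put
\[\alpha=\frac{\E AXYZ}{\E XYZ},\quad\zeta=\frac{\E XYZ}{\E XY},\quad\omega=\frac{\E(XY)^{1+\kappa}}{(\E XY)^{1+\kappa}},\quad z=\E Z,\]
and define the potential
\[\Phi=\alpha\,\zeta^\eta\,\omega^{-\eta/2}z^{-\kappa^3}.\]
H\"older's inequality gives $\omega\ge1$ and $z^{-\kappa}\le\omega\zeta^{-2}$. Therefore, $\Phi\le\alpha\zeta^{\eta/2}\omega^{-\eta/4}\le1$.

Taking $X=Y=Z=1$ gives a configuration with $\Phi\ge\delta/2$. The potential can be multiplied by $1+\kappa^4$ only $O(L^{33})$ times. So we may fix a configuration of level $\ell=O(L^{33})$ with $\Phi\ge\delta/2$ such that no configuration of level at most $\ell'+5$ has potential more than $(1+\kappa^4)\Phi$. It satisfies
\begin{equation}\label{sizes}
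\alpha\ge\delta/2,\qquad\omega,\ \zeta^{-1}\le\exp(O(L^3)),\qquad z\ge1/M.
\end{equation}
Rescale $X$ and $Y$ to have mean $1$, and set them to zero on sets whose size is not in $[N_\ell]$. They remain bounded by $\tau^{-\ell}$, so $\E XY$ is negligibly far from $1$, by Lemma~\ref{dec}.

Here is how we use extremality. Let $\mu'$ be a positive combination, of mass at most $2$, of poor boxes in our subcube with levels between $\ell$ and $\ell'+2$. Take non-negative functions $X'\le X$, $Y'\le Y$, $Z'\le Z$ of $U,V,W$, which may depend on the box. Let $R_0,\dots,R_5$ be the $\mu'$-integrals of
\[AX'Y'Z',\quad X'Y'Z',\quad X'Y',\quad(X'Y')^{1+\kappa},\quad Z',\quad1,\]
each divided by its value for $(\mu,X,Y,Z)$. Then
\begin{equation}\label{ext}
R_0\le(1+2\kappa^4)\,R_1^{1-\eta}R_2^{\eta(1-\kappa)/2}R_3^{\eta/2}R_4^{\kappa^3}R_5^{\eta\kappa/2-\kappa^3}+\tau.
\end{equation}
Indeed, replace each box by the third faces of a frame one level deeper. Those which do not give configurations contribute $O(\tau^3)$ to $R_0$. On each of the others we use extremality, and we then sum by H\"older's inequality, since the exponents add up to $1$. Note that $R_4^{\kappa^3}\le1+O(L^{-12})$ always holds, by~\eqref{sizes}.

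We will combine~\eqref{ext} with the following form of the AM--GM inequality, valid for non-negative weights $c_i$ with sum $1$:
\begin{equation}\label{amgm}
\prod_ix_i^{c_i}\le\sum_ic_ix_i-\min(c_j,c_k)(\sqrt{x_j}-\sqrt{x_k})^2.
\end{equation}

\begin{claim}\label{unif}
Consider the $i$th face of a random frame of depth at most $\ell+3$. The averages on it of $AXYZ$, $XYZ$, $XY$, $Z$, $X$ and $Y$, divided by their averages on $\mu$, are within $o(1)$ of $1$ in $L^1$.
\end{claim}

\begin{proof}
Apply~\eqref{ext} to each face, with $R_5=1$. Each $R_j$ has mean negligibly far from $1$. Averaging and using~\eqref{amgm} gives $\E(\sqrt{R_j}-1)^2=O(\kappa)$ for $1\le j\le4$. The claim for $R_0$ then follows from~\eqref{ext}. The averages of $X$ and $Y$ have means close to $1$ and product close to $R_2$, so they too are close to $1$.
\end{proof}

\begin{claim}\label{split}
Let $\mu'$ be $\mu$, or its decomposition into faces as above, and take $Y'=Y$ and $Z'=Z$. Then $R_0,R_1,R_2,R_3$ differ from one another by $O(L^{-4})$. The same holds with $X$ and $Y$ interchanged.
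\end{claim}

\begin{proof}
Apply~\eqref{ext} and~\eqref{amgm} to $X'$ and to $X-X'$, and add. Up to negligible errors, the two values of each of $R_0,R_1,R_2$ sum to $1$, and those of $R_3$ sum to at most $1$. Hence, in both cases, $\eta(\sqrt{R_j}-\sqrt{R_2})^2=O(\eta\kappa+L^{-12})$ for $j=1,3$. It follows that $R_0\le R_2+O(L^{-4})$ in both cases, which also forces the reverse inequality.
\end{proof}

\begin{claim}\label{prune}
There is a spread function $X^\circ\le X$ with $\E X^\circ\ge1-2\eps$ and $(X^\circ)^\kappa\le2\E X^{1+\kappa}$. There is a corresponding function $Y^\circ\le Y$.
\end{claim}

\begin{proof}
By Claim~\ref{split} and Lemma~\ref{dec}, the density $\tilde X=X^{1+\kappa}/\E X^{1+\kappa}$ is within $O(L^{-4})$ of $X$ in $L^1$. So restricting $X$ to the set where $X^\kappa\le2\E X^{1+\kappa}$ loses mass $O(L^{-4})$. Call the restriction $X_1$. By~\eqref{sizes}, $X_1\le M$. It suffices to show that
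\[\min_{0\le X^\circ\le X_1}\Big(\E(X_1-X^\circ)+\xi^{-1}\E_{(U,F)}\max_{\theta'}(X^\circ(c)-1)_+\Big)\le\eps.\]
If not, the minimax theorem gives a measure $\lambda$ on cells, whose marginal on sites has density at most $\xi^{-1}$, such that $\E X_1\min(1,\psi)\ge|\lambda|+\eps$. Here $|\lambda|$ is the total mass, and $\psi$ is the density, on sets with size in $[N_\ell]$, of the resulting measure on $U\sd t$ with respect to the law of $U$ under $\mu$. In particular,
\begin{equation}\label{dual}
\E\tilde X\min(1,\psi)\ge|\lambda|+\eps/2.
\end{equation}

We turn a cell $(U_0,F,\theta')$ into a random box. Draw $t\subseteq F$, a uniformly random $F'\subseteq t$ of size $N_{\ell'+1}$, and a Bohr set $V_0$ of level $\ell$ disjoint from $(U_0\sd t)\cup F'$. Write $1$ on $U_0\sd t$, $2$ on $V_0$ and $3$ elsewhere. Take the box of level $\ell'+2$ with frequencies $\theta'$ and free set $F'$, whose default letter is the one now on $F'$.

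Let $\mu_\lambda$ be the resulting combination of boxes. By absorption, its marginal on $U$ is negligibly far from the measure defining $\psi$. Given $U$, the set $V$ is obtained from $V_0$ by inserting a deeper Bohr set inside $F'\setminus U$. Under the plain law, $F'\setminus U$ is uniformly placed outside $U$, so conditioning on it and on the inserted set has a tiny effect on any bounded test function, by Lemma~\ref{dec}. This remains true under our law, whose density is at most $\xi^{-1}\beta^{-O(1)}$. Hence, as in the proof of absorption, $\mu_\lambda$ is negligibly far from $\psi(U)\mu$ on the support of $X$.

Put $s=\eps/4$ and apply~\eqref{ext} with $\mu'=\mu+s\mu_\lambda$, $X'=X/(1+s\psi)$, $Y'=Y$ and $Z'=Z$. Up to negligible errors, $R_0=R_1=R_2=1$, $R_5=1+s|\lambda|$ and, by~\eqref{dual},
\[R_3=\E\tilde X(1+s\psi)^{-\kappa}\le1-\kappa s(|\lambda|+\eps/2)+\kappa s^2.\]
This gives $1\le(1+O(L^{-12}))\exp(-\eta\kappa\eps^2/32)$, which is false.
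\end{proof}

\subsection{Finding many lines}

In what follows, $a_i,b_j,c_k$ for $i,j,k\in[T]$ are disjoint plain sets of level $\ell+3$, and each index set carries the probability measure proportional to the Bohr weight.

Suppose that $U$ is plain of level $\ell$ and that the $a_i$ and $b_j$ are chosen in a random set $F$ of size $N_{\ell+2}$, lying inside or outside $U$. Lemmas~\ref{bog} and~\ref{samp}, together with Markov's inequality, give the following. For all but a $\xi^{1/4}$ proportion of the pairs $(U,F)$, with probability at least $1-\tau^{1/4}$, the matrix $B(i,j)=X^\circ(U\sd(a_i\cup b_j))$ satisfies
\begin{equation}\label{rect}
B(E\times E')\le(1+\eps)|E||E'|+\tau^{2/3}\quad\text{for all }E,E'.
\end{equation}
The exceptional proportion stays negligible under any law of density $\beta^{-O(1)}$. The same statements hold for $Y^\circ$.

\begin{claim}\label{lower}
$\zeta\ge(1-o(1))z$.
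\end{claim}

\begin{proof}
Draw $(U,V,W)$ from $\mu$, with the $a_i$ inside $W$ and the $b_j,c_k$ inside $V$. Put
\[g(i,j)=X^\circ(U\cup a_i\cup b_j),\quad h(k,j)=Y^\circ(V\setminus(b_j\cup c_k)),\quad f(i,k)=Z((W\cup c_k)\setminus a_i)/z.\]
The three arguments partition $\Omega$ and, by absorption, describe a point whose law is negligibly far from $\mu$. So the expectation of $\E fgh$ is at most $(1+o(1))\zeta/z$. It remains to check that Lemma~\ref{tri} applies with high probability, with $p=L^{12}$.

By Lemma~\ref{dec}, the $a_i,b_j$ are almost uniformly placed outside $U$ given $U$. So $g$ and $h$ satisfy~\eqref{rect}, which implies~\eqref{ra} and~\eqref{rb}. Their means are at most $1+2\eps$, except with probability $O(\tau^{1/4})$, and have expectation $1-o(1)$. They are therefore $1-o(1)$ with high probability. Finally, a row or column average of $zf$ is, up to a negligible error, the average of $Z$ as a Bohr set of level $\ell+3$ is moved into or out of $W$ at a random point of $\mu$. By absorption, this is a conditional expectation of the average of $Z$ on a face of a frame of depth $\ell+3$. So Claim~\ref{unif} gives the condition on $f$.
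\end{proof}

Now take a random frame $(x,I,F)$ of depth $\ell+1$ and choose the $a_i,b_j,c_k$ inside $F$. From here on, $U,V,W$ denote the letter classes of $x$ in $\Omega\setminus I$. Each triple $(i,j,k)$ gives a line $\mathcal L$, with ones on $U\cup a_i$, twos on $V\cup b_j$, threes on $W\cup c_k$ and wildcards on the rest of $I$. The points $\mathcal L(3),\mathcal L(2),\mathcal L(1)$ depend only on $(i,j),(i,k),(j,k)$, respectively, and are samples from the three faces.

Reweight the three index sets by $X^\circ(U\cup a_i)$, $Y^\circ(V\cup b_j)$ and $Z(W\cup c_k)/z$, and put
\[f(i,j)=\frac{(AZ)(\mathcal L(3))}{\alpha\zeta},\qquad g(i,k)=\frac{(AY^\circ)(\mathcal L(2))}\alpha,\qquad h(j,k)=\frac{(AX^\circ)(\mathcal L(1))}\alpha.\]
We show that Lemma~\ref{tri} applies with high probability, with $p=L^4$.

By Claim~\ref{split}, replacing $X,Y$ by $X^\circ,Y^\circ$ removes only an $o(1)$ proportion of the mass of $AXYZ$ and of $XYZ$. So, by Claim~\ref{unif}, the three index sets have mass $1+o(1)$, and $g$ and $h$ have mean $(1+o(1))\zeta/z$. The mean of $Y^\circ(\mathcal L(2))$ is also $(1+o(1))\zeta/z$, and it is at most $1+o(1)$ by~\eqref{rect}. With Claim~\ref{lower}, this shows that $\zeta=(1+o(1))z$.

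Next, $f\le e^p$ by~\eqref{sizes}. Apply Claim~\ref{split} to the third faces, restricting $X$ in each face to the rows on which the marginal of $f$ is too large, and then to those on which it is too small. Doing the same for $Y$, we see that both marginals are within $o(1)$ of $1$ in $L^1$. Condition~\eqref{ra} follows from~\eqref{rect}, since $\alpha\ge\delta/2$.

It remains to verify~\eqref{rb}, which we do for $g$. Restrict the second face to the free set $\Omega'\subseteq F$ from Lemma~\ref{samp}, keeping the default letter on $F\setminus\Omega'$. Except with probability $\xi^{\Omega(1)}$, this box is poor and satisfies the conclusion of Lemma~\ref{bog} for $Y^\circ$. For families $E,E'$, apply~\eqref{ext} to this box with $X'=X^\circ1_E$, $Y'=Y^\circ$ and $Z'=Z1_{E'}$. Put
\[\sigma=\exp(-L^8),\qquad e_1=\E X'+\sigma,\qquad e_2=\E Z'/z+\delta^3.\]
Lemma~\ref{bog} and Claim~\ref{lower} give $R_1\le(1+o(1))e_1e_2$ and $R_2\le(1+o(1))e_1$. The pointwise bounds in Claim~\ref{prune} give $R_3\le5R_2$. Therefore,
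\[R_0\le(1+o(1))\,e_1^{1-\eta\kappa/2}e_2^{1-\eta}+\tau\le(1+o(1))\,e_1e_2,\]
since $\sigma^{-\eta\kappa}$ and $\delta^{-3\eta}$ are both $1+o(1)$. By Lemma~\ref{samp}, the maximum over $E,E'$ of the sample version of $R_0-(1+o(1))e_1e_2$ has expectation at most a negligible quantity. This maximum is at least $-\sigma$, as we may take $E$ and $E'$ empty. So it is at most $\sigma^{1/2}$ with high probability, which gives~\eqref{rb}.

Lemma~\ref{tri} now shows that $\E fgh\ge1/2$ with high probability. Every non-zero term comes from a line contained in $A$, and all the weights and densities involved are at most $\beta^{-O(1)}$. Hence, our box has $\Lambda\ge\beta^{O(1)}>N^{-2}$, contradicting the fact that it is poor. Since $N^{2\ell_*+4}=\exp(L^{O(1)})$, this proves Theorem~\ref{count}, and with it Theorem~\ref{main}.

\medskip

We end by noting what follows for longer lines. Let $m,r\ge2$ and $t=HJ(m,r)$. Take $t$ blocks, the $i$th of length $n_i=HJ(4,r^{(m+3)^{n_1+\dots+n_{i-1}+t}})$. Working from the last block to the first, as in~\cite{S88}, we can choose a line in each block on which the letters $1,2,3,4$ are interchangeable. This reduces a colouring with $m+3$ letters to a colouring of $[m]^t$. By Theorem~\ref{main}, $HJ(m+3,r)$ is therefore at most a tower of height $O(HJ(m,r))$, so one application of the tower function now pays for three letters. We have not been able to decide whether a fixed number of exponentials suffices for $HJ(5,r)$.

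\begin{thebibliography}{99}

\bibitem{AFKK} N. Alon, W. Fernandez de la Vega, R. Kannan and M. Karpinski, Random sampling and approximation of MAX-CSPs, \emph{J. Comput. System Sci.} 67 (2003), 212--243.

\bibitem{BKLM1} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, On approximability of satisfiable $k$-CSPs: VI, arXiv:2411.15133.

\bibitem{BKLM2} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, Reasonable bounds for combinatorial lines of length three, arXiv:2411.15137.

\bibitem{Ch02} M.-C. Chang, A polynomial bound in Freiman's theorem, \emph{Duke Math. J.} 113 (2002), 399--419.

\bibitem{C18} D. Conlon, Monochromatic combinatorial lines of length three, arXiv:1810.09767.

\bibitem{CS10} E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, \emph{Geom. Funct. Anal.} 20 (2010), 1367--1396.

\bibitem{G01} W. T. Gowers, A new proof of Szemer\'edi's theorem, \emph{Geom. Funct. Anal.} 11 (2001), 465--588.

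\bibitem{G10} W. T. Gowers, Decompositions, approximate structure, transference, and the Hahn--Banach theorem, \emph{Bull. Lond. Math. Soc.} 42 (2010), 573--606.

\bibitem{GS06} R. Graham and J. Solymosi, Monochromatic equilateral right triangles on the integer grid, in \emph{Topics in Discrete Mathematics}, Springer, 2006, 129--132.

\bibitem{HJ63} A. W. Hales and R. I. Jewett, Regularity and positional games, \emph{Trans. Amer. Math. Soc.} 106 (1963), 222--229.

\bibitem{HM13} A. W. Harrow and A. Montanaro, Testing product states, quantum Merlin--Arthur games and tensor optimization, \emph{J. ACM} 60 (2013), Art. 3.

\bibitem{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, Quasipolynomial bounds for the corners theorem, arXiv:2504.07006.

\bibitem{KLM24} Z. Kelley, S. Lovett and R. Meka, Explicit separations between randomized and deterministic number-on-forehead communication, \emph{Proc. STOC 2024}.

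\bibitem{KM23} Z. Kelley and R. Meka, Strong bounds for 3-progressions, \emph{Proc. FOCS 2023}, 933--973.

\bibitem{L16} M. Lavrov, An upper bound for the Hales--Jewett number $HJ(4,2)$, \emph{SIAM J. Discrete Math.} 30 (2016), 1333--1342.

\bibitem{M26} Y. Mouhib, Upper bounds and bracket ceilings for Hales--Jewett numbers, arXiv:2612.00469.

\bibitem{P12} D. H. J. Polymath, A new proof of the density Hales--Jewett theorem, \emph{Ann. of Math.} 175 (2012), 1283--1327.

\bibitem{Sa12} T. Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE} 5 (2012), 627--655.

\bibitem{S88} S. Shelah, Primitive recursive bounds for van der Waerden numbers, \emph{J. Amer. Math. Soc.} 1 (1988), 683--697.

\end{thebibliography}

\end{document}
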